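\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Sph}{\mathbb S}
\newcommand{\He}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sing}{\operatorname{sing}}

\begin{document}

\title[Stationary harmonic mappings on Carnot groups]{Failure of Partial Regularity for Stationary Harmonic Mappings on Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
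We show that the Evans--Bethuel partial regularity theorem fails on every nonabelian Carnot group other than the first Heisenberg group $\He^1$: a stationary harmonic map into a closed manifold can be singular on a set of positive Haar measure. On the same groups, energy monotonicity and small energy regularity fail for smooth harmonic maps. On $\He^1$, the energy identity fails for maps into the round two-sphere. The main ingredient is that the conservation law for the pull-back metric has nonnegative solutions which are localized in homogeneous codimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

Partial regularity is a central question for harmonic maps in supercritical dimensions. Weak solutions can be discontinuous everywhere, as Rivi\`ere \cite{Riviere} showed. In contrast, Evans \cite{Evans} and Bethuel \cite{Bethuel} proved that a \emph{stationary} harmonic map on a domain of $\R^n$ is smooth outside a closed $\mathcal H^{n-2}$-null set. Jiang--Li--Yu \cite{JLY} recently showed that this set can have dimension $n-2$. The purpose of this article is to decide whether the Evans--Bethuel theorem extends from Euclidean spaces to Carnot groups.

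Let $G$ be a Carnot group with Lie algebra $\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$, and fix an inner product on $\mathfrak g_1$. We regard an orthonormal basis $X_1,\dots,X_d$ of $\mathfrak g_1$ as left invariant vector fields, and write $\nabla_b=(X_1,\dots,X_d)$ and $\Delta_b=\sum_iX_i^2$. We denote by $\delta_r$ the dilations, by $Q=\sum_k k\dim\mathfrak g_k$ the homogeneous dimension, and by $B_r(x)$ the Carnot--Carath\'eodory balls. Integrals are taken with respect to Haar measure.

For a smooth closed Riemannian manifold $(N,g)$ and an open set $\Omega\subset G$, let $W^{1,2}_b(\Omega,N)$ be the space of maps with finite energy
$$
E(u,\Omega)=\int_\Omega|\nabla_bu|^2dx .
$$
A map in this space is \emph{weakly harmonic} if it is a weak solution of $\tau_g(u):=\sum_i\nabla_{X_i}X_iu=0$. A vector field $V$ is a \emph{contact field} if every $[X_i,V]$ is horizontal. The flows of compactly supported contact fields preserve $W^{1,2}_b$, and differentiating the energy along them gives the following condition.

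\begin{definition}[Stationary harmonic maps]\label{def: stationary}
A weakly harmonic map $u\in W^{1,2}_b(\Omega,N)$ is stationary if, for every smooth compactly supported contact field $V$ on $\Omega$,
\begin{equation}\label{eq: stationary}
\int_\Omega\Big(\frac12|\nabla_bu|^2\dv V-\sum_i\langle X_iu,[X_i,V]u\rangle\Big)dx=0 .
\end{equation}
\end{definition}

If $G$ is abelian, this is the usual definition, and it implies the monotonicity inequality
\begin{equation}\label{eq: monotonicity}
r^{2-Q}E(u,B_r(x))\le C\,R^{2-Q}E(u,B_R(x)),\qquad 0<r\le R,
\end{equation}
with $C=1$. Besides partial regularity, this inequality underlies Schoen's small energy estimate for smooth harmonic maps \cite{Schoen}, Lin's theory of defect measures \cite{Lin}, and the energy identities of Lin--Rivi\`ere \cite{LR} and Naber--Valtorta \cite{NV}.

Harmonic maps from sub-Riemannian domains were introduced by Jost--Xu \cite{JX}, and in CR geometry by Barletta--Dragomir--Urakawa \cite{BDU}. Haj\l asz--Strzelecki \cite{HS} proved H\"older continuity of sphere-valued critical points of the scale invariant $Q$-energy. The work closest to ours is that of Wang \cite{Wang}, who proved that a weakly harmonic map on a Carnot group is smooth wherever its rescaled energy is small on all small balls. This gives partial regularity for maps which obey \eqref{eq: monotonicity}. To our knowledge, it has remained open whether stationarity in the variational sense implies partial regularity on nonabelian groups, and whether smooth harmonic maps obey \eqref{eq: monotonicity} there. In this article, ``stationary'' always refers to Definition \ref{def: stationary}, and no monotonicity is assumed.

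We write $\sing(u)$ for the set of points near which $u$ has no continuous representative. Our main result is the following.

\begin{theorem}\label{thm: main}
Let $G$ be a nonabelian Carnot group which is not isomorphic to $\He^1$. Let $\Omega\subset G$ be bounded and open, and let $\e>0$. Then there are a smooth Riemannian metric $g$ on a torus $N$ and a stationary harmonic map $u\in W^{1,2}_b(\Omega,N)$ such that
$$
|\Omega\setminus\sing(u)|<\e .
$$
Moreover:
\begin{enumerate}
\item $u$ is the strong $W^{1,2}_b$ limit of smooth harmonic maps $u_k:\Omega\to(N,g_k)$, where $g_k\to g$ in $C^\infty$.
\item If $G=\He^n=\CC^n\times\R$ with $n\ge2$, then $\partial_tu$ and $|\nabla_bu||\partial_tu|$ are integrable, and \eqref{eq: stationary} holds for all smooth compactly supported vector fields $V$.
\end{enumerate}
\end{theorem}

Some Carnot groups have few contact fields, but (1) and (2) show that this is not the cause of the failure. On a Euclidean domain, (1) alone implies stationarity and hence partial regularity. Thus, among Carnot groups other than $\He^1$, the Evans--Bethuel theorem holds exactly for the abelian ones.

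The singular map is assembled from rescaled copies of one smooth solution, which we call the bubble.

\begin{theorem}\label{thm: bubble}
Let $G$ be as in Theorem \ref{thm: main}. There are a smooth Riemannian torus $(N_0,g_0)$ and a nonconstant smooth harmonic map $v:G\to N_0$ with
$$
E(v,B_R(0))\le CR^{Q-3}\qquad\text{for all }R\ge1 .
$$
\end{theorem}

Letting $R\to\infty$, we see that \eqref{eq: monotonicity} fails for every constant $C$. Also, the smooth harmonic maps $v\circ\delta_k$ have energy $O(1/k)$ on $B_1(0)$ and are not equicontinuous at $0$. So small energy regularity fails too.

The proof of Theorem \ref{thm: main} has four steps:
\begin{enumerate}
\item Reduce to two types of model groups with a distinguished central direction.
\item Find a nonnegative solution of the conservation law which is invariant in that direction and compactly supported in the others.
\item Construct a decaying solution of a linear equation which rotates in the central direction, and use Step 2 to find a target metric for which it is harmonic.
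\item Cut off small copies of this bubble, and absorb the exponentially small errors into the target metric.
\end{enumerate}
The conservation law is the sub-Riemannian form of the stress-energy identity of Baird--Eells \cite{BE}. Evading a scaling obstruction by an internal rotation is familiar from Coleman's $Q$-balls \cite{Coleman}. The idea of prescribing a singular set by adjusting a smooth ambient metric appears in Simon's work on minimal hypersurfaces \cite{Simon}.

On Heisenberg groups, bubbles also exist for round targets.

\begin{theorem}\label{thm: spheres}
Let $\He^n=\CC^n\times\R$ carry its standard sub-Riemannian metric.
\begin{enumerate}
\item If $n\ge2$, there is a nonconstant smooth harmonic map $v$ from $\He^n$ to a round sphere with $E(v,B_R(0))\le CR^2$ for all $R>0$.
\item There are smooth harmonic maps $u_k:\He^1\to\Sph^2$, converging locally weakly to a constant, such that
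$$
|\nabla_bu_k|^2dz\,dt\rightharpoonup\Theta\,dt|_{\{z=0\}}\qquad\text{with }\Theta\notin8\pi\mathbb Z .
$$
In particular, $\Theta$ is not a sum of energies of harmonic maps $\Sph^2\to\Sph^2$.
\end{enumerate}
\end{theorem}

Two cases are not settled here. We do not decide whether partial regularity holds on $\He^1$, where our bubbles have scale invariant energy. The metric in Theorem \ref{thm: main} is built with cut-off functions, so the question also remains open for real analytic targets.

\section{Conservation law}

\subsection{Model groups}

We use two types of Carnot groups $\Gamma$. In both, Haar measure is Lebesgue measure.

\emph{Type I.} Here $\Gamma=\R^d\times\R$ with $d\ge3$, and
$$
X_i=\partial_{x_i}+\frac12\sum_kb_{ki}x_k\partial_t,\qquad T=\partial_t,\qquad[X_i,X_k]=b_{ik}T,
$$
where $b$ is a skew-symmetric matrix with $\dim\ker b\le1$.

\emph{Type II.} Here $\Gamma=\R^3\times\R$ is the Engel group, with horizontal frame $X,Y$, where
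$$
X=\partial_x-y\partial_z-z\partial_t,\quad Y=\partial_y,\quad Z=[X,Y]=\partial_z,\quad T=[X,Z]=\partial_t .
$$
We also write $x_1$ for the coordinate $x$.

\begin{lemma}\label{lem: reduction}
Let $G$ be as in Theorem \ref{thm: main}. There is a surjective graded homomorphism $P$ from $G$ to a model group $\Gamma$ which acts on $\mathfrak g_1$ as an orthogonal projection.
\end{lemma}

\begin{proof}
Suppose that $\dim\mathfrak g_1\ge3$. Choose a nonzero linear form $\lambda$ on $\mathfrak g_2$. Then $b=\lambda([\cdot,\cdot])$ is a nonzero skew form on $\mathfrak g_1$. Let $\mathfrak w$ be a hyperplane in $\ker b$, or $\{0\}$ if $\ker b=\{0\}$. The quotient by the ideal $\mathfrak w\oplus\ker\lambda\oplus\mathfrak g_3\oplus\cdots$ is of type I.

If $\dim\mathfrak g_1=2$, then $\dim\mathfrak g_2=1$, and $\mathfrak g_3\ne0$ since $G\not\cong\He^1$. Divide by a hyperplane of $\mathfrak g_3$ and by all higher layers. In the quotient, choose an orthonormal basis $X,Y$ of $\mathfrak g_1$ with $[Y,\mathfrak g_2]=0$. This gives type II.
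\end{proof}

If $u$ is smooth and harmonic on an open subset of $\Gamma$, then so is $u\circ P$, and $|\nabla_b(u\circ P)|=|\nabla_bu|\circ P$. For bounded $\Omega\subset G$, the push-forward of $dx|_\Omega$ by $P$ has bounded density and bounded support.

Let $H=\Gamma/\exp(\R T)$, so that $\Gamma=H\times\R$ as a manifold. The group $H$ is $\R^d$ in type I and $\He^1$ in type II. Its homogeneous dimension $q$ is $d$ or $4$, respectively. In both cases
$$
q\ge3 .
$$
We write $I_r\subset H$ for the open coordinate cube with sides $(-r,r)$. A tensor on $\Gamma$ is called \emph{invariant} if its components in the left invariant frame do not depend on $t$. We then view these components, and the support of the tensor, as living on $H$.

\subsection{The divergence equation}

For a symmetric $2$-tensor $\gamma$, put $\tr\gamma=\sum_i\gamma(X_i,X_i)$ and
$$
\Div\gamma(V)=\sum_i\Big(X_i\big(\gamma(X_i,V)\big)-\gamma(X_i,[X_i,V])\Big)-\frac12V(\tr\gamma).
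$$
This expression is tensorial in $V$, so $\Div\gamma$ is a $1$-form. For a smooth map $u$ into $(N,g)$, the identity $\nabla_{X_i}Vu=\nabla_VX_iu+[X_i,V]u$ gives the conservation law
\begin{equation}\label{eq: conservation}
\Div(u^*g)(V)=\langle\tau_g(u),Vu\rangle_g .
\end{equation}
Integrating it, we see that smooth harmonic maps satisfy \eqref{eq: stationary} for every compactly supported $V$.

We now write out the equation $\Div\gamma=f$ for invariant tensors. In type I, let
$$
\gamma_H=(\gamma(X_i,X_k))_{i,k},\qquad S=\gamma_H-\tfrac12(\tr\gamma)\mathrm{Id},\qquad J=(\gamma(X_i,T))_i .
$$
Since $d\ge3$, any symmetric matrix $S$ can occur, with $\gamma_H=S-\frac{\tr S}{d-2}\mathrm{Id}$. With $f_H=(f(X_i))_i$ and $f_T=f(T)$, the equation is
\begin{equation}\label{eq: type I}
\dv S+bJ=f_H,\qquad \dv J=f_T .
\end{equation}
In type II, let $a=\frac12(\gamma_{XX}-\gamma_{YY})$, $c=\gamma_{XY}$ and $h=\frac12\tr\gamma$. The equation is
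\begin{equation}\label{eq: type II}
\begin{aligned}
Xa+Yc+\gamma_{YZ}&=f_X, &\quad X\gamma_{XZ}+Y\gamma_{YZ}-Zh-\gamma_{XT}&=f_Z,\\
Xc-Ya-\gamma_{XZ}&=f_Y, & X\gamma_{XT}+Y\gamma_{YT}&=f_T .
\end{aligned}
\end{equation}
Here $X$ acts as $\partial_x-y\partial_z$, and so commutes with $Z$. In both types, the components of $\gamma$ with two nonhorizontal indices do not occur.

\begin{proposition}\label{prop: divergence}
The following hold in the class of smooth invariant tensors on $\Gamma$.
\begin{enumerate}
\item[(a)] There is a linear operator $\mathcal S$ with $\Div\mathcal Sf=f$ for all $f$. It is continuous in $C^\infty_{\rm loc}$, and $\|\mathcal Sf\|_{C^0(I_r)}\le C_r\|f\|_{C^2(I_r)}$.
\item[(b)] If the components of $\gamma_0$ are Schwartz functions and $\Div\gamma_0$ has compact support in $I_1$, then $\Div\gamma_0=\Div\gamma_1$ for some $\gamma_1$ with compact support in $I_1$.
\item[(c)] There is $\gamma_2\ge0$ with compact support in $I_2$ such that $\Div\gamma_2=0$ and $\gamma_2$ is positive definite on $\overline{I_1}$.
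\end{enumerate}
\end{proposition}

\begin{proof}
(a) In type I, take $J=(\int_0^{x_1}f_T\,dx_1,0,\dots,0)$, and take $S$ diagonal with $S_{kk}=\int_0^{x_k}(f_H-bJ)_k\,dx_k$. In type II, take $a=c=h=0$. Then \eqref{eq: type II} determines $\gamma_{YZ}$, $\gamma_{XZ}$ and $\gamma_{XT}$, and $\gamma_{YT}$ is found by integrating from $y=0$.

(b) We use an elementary fact, proved by integrating in one variable at a time: if a test function on an open cube has vanishing moments of all orders less than $k$, then it is a sum of $k$-th order partial derivatives of test functions on that cube.

Choose $\gamma'$ with compact support in $I_1$ whose components have the same moments of order at most $2$ as those of $\gamma_0$. Put $f=\Div(\gamma_0-\gamma')$, which has compact support in $I_1$. The adjoints of the operators in \eqref{eq: type I} and \eqref{eq: type II} do not raise the degree of a polynomial. Hence the moments of $f$ of order at most $2$ vanish. It suffices to solve $\Div\gamma''=f$ with compact support in $I_1$, and to take $\gamma_1=\gamma'+\gamma''$.

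In type I, write $f_T=\dv J$, where the components of $J$ are sums of second derivatives of test functions. Then
$$
(f_H-bJ)_k=\sum_{i,l}\partial_i\partial_l\alpha_{k,il},\qquad\alpha_{k,il}=\alpha_{k,li}\in C_c^\infty(I_1).
$$
The symmetric matrix $S_{ik}=\sum_l\partial_l(\alpha_{k,il}+\alpha_{i,kl}-\alpha_{l,ik})$ solves \eqref{eq: type I}.

In type II, take $a=0$ and use three of the equations \eqref{eq: type II} to define $\gamma_{YZ}$, $\gamma_{XZ}$ and $\gamma_{XT}$ in terms of $c$ and $h$. The remaining equation becomes
\begin{equation}\label{eq: last}
\partial_y\gamma_{YT}=F-X(X^2-Y^2)c+XZh,
\end{equation}
where $F=f_T-X(Yf_X-Xf_Y-f_Z)$. The moments of $F$ of order at most $2$ vanish, so
$$
\int F\,dy=\partial_x^3\alpha_1+\partial_x\partial_z\alpha_2+\partial_z^2\alpha_3
$$
for some test functions $\alpha_i(x,z)$ on $(-1,1)^2$. Choose $\rho_0,\rho_1\in C_c^\infty(-1,1)$ with $\int y^k\rho_l\,dy=\delta_{kl}$ for $0\le k\le3$, and set
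$$
c=\rho_0(y)\alpha_1,\qquad h=\rho_1(y)\alpha_3-\rho_0(y)\alpha_2 .
$$
Then
$$
\int X^3c\,dy=\partial_x^3\alpha_1,\qquad \int XY^2c\,dy=0,\qquad\int XZh\,dy=-\partial_x\partial_z\alpha_2-\partial_z^2\alpha_3 .
$$
So the right side of \eqref{eq: last} has zero integral in $y$, and there is a solution $\gamma_{YT}\in C_c^\infty(I_1)$.

(c) Let $\chi\in C_c^\infty(I_2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $I_1$. Put $\psi=\chi^4$.

In type I, let $\Pi$ be the orthogonal projection onto the range of $b$. Let $b^+$ be the skew-symmetric matrix which inverts $b$ on its range and vanishes on $\ker b$. Then $S=-\psi\Pi$ and $J=b^+\nabla\psi$ solve \eqref{eq: type I} with $f=0$. Since $\operatorname{rank}b\ge d-1$,
$$
\gamma_H=\psi\Big(\frac{\operatorname{rank}b}{d-2}\,\mathrm{Id}-\Pi\Big)\ge\frac{\psi}{d-2}\,\mathrm{Id}.
$$
In type II, take $\gamma_{XX}=2\psi$, $\gamma_{YY}=4\psi$ and $\gamma_{XY}=0$, so that $a=-\psi$ and $h=3\psi$. Put
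$$
\gamma_{YZ}=X\psi,\quad\gamma_{XZ}=Y\psi,\quad\gamma_{XT}=2YX\psi-2Z\psi,\quad\gamma_{YT}=-2X^2\psi .
$$
Since $XY=YX+Z$, these solve \eqref{eq: type II} with $f=0$.

In both types, the horizontal block is at least $C^{-1}\chi^4\,\mathrm{Id}$, and the mixed components are bounded by $C\chi^2$. We take the remaining block to be $A\tilde\chi\,\mathrm{Id}$, where $0\le\tilde\chi\in C_c^\infty(I_2)$ equals $1$ on $\supp\chi$. For large $A$, Young's inequality gives the required positivity.
\end{proof}

Part (c) is false on $\R^d$ for $d\ge3$, since testing with the radial vector field gives $\int\tr\gamma_2=0$. On $\Gamma$, the commutator term in $\Div$ removes this obstruction.

\section{Construction of the bubble}

In this section we work on the group $M=\Gamma/\exp(2\pi\mathbb ZT)$, which is $H\times\Sph^1$ as a manifold. A function $\phi:M\to\CC$ is \emph{equivariant} if $\phi(x,t)=e^{it}\varphi(x)$ with $x\in H$. We write $|x|$ for the Carnot--Carath\'eodory distance from $x$ to $0$ in $H$.

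\begin{lemma}\label{lem: green}
Let $f$ be smooth, equivariant and compactly supported. Then $-\Delta_b\phi=f$ has a unique equivariant solution $\phi=\mathcal Gf$ with $\phi,\nabla_b\phi\in L^2(M)$. It is smooth, and there is $\kappa=\kappa(\Gamma)>0$ such that every left invariant differential operator $D$ satisfies
\begin{equation}\label{eq: decay}
|D\phi(x,t)|\le C_{D,f}\,e^{-\kappa|x|}.
\end{equation}
\end{lemma}

\begin{proof}
By Chow's theorem, $\exp(\pi T)$ is a finite product of elements $\exp(sX_i)$. Right translations are isometries of $L^2(M)$, and $\|\phi(\cdot\exp(sX_i))-\phi\|_2\le|s|\|X_i\phi\|_2$. Hence every equivariant $\phi$ satisfies
\begin{equation}\label{eq: gap}
2\|\phi\|_2=\|\phi(\cdot\exp(\pi T))-\phi\|_2\le C\|\nabla_b\phi\|_2 .
\end{equation}
The Lax--Milgram theorem gives existence and uniqueness, and H\"ormander's theorem \cite{Hormander} gives smoothness.

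For the decay we use Agmon's weighted estimate. Let $w=e^{\kappa\min(|x|,R)}$, so that $|\nabla_bw|\le\kappa w$. Testing the equation with $w^2\bar\phi$ gives
$$
\|\nabla_b(w\phi)\|_2^2=\operatorname{Re}\int w^2f\bar\phi+\int|\nabla_bw|^2|\phi|^2\le C_f+\kappa^2\|w\phi\|_2^2 .
$$
For small $\kappa$, \eqref{eq: gap} bounds $\|w\phi\|_2$ independently of $R$. If $B_1(p)$ misses $\supp f$, hypoellipticity gives $|D\phi(p)|\le C_D\|\phi\|_{L^2(B_1(p))}$. The constant is independent of $p$ by left invariance. This proves \eqref{eq: decay}.
\end{proof}

We shall use Bony's unique continuation theorem \cite[Section 4]{Bony} in the following form. Suppose that real analytic vector fields $X_i$ and their brackets span every tangent space of a connected open set. Then a solution of $\sum_iX_i^2\phi=0$ on that set which vanishes on a nonempty open subset vanishes identically.

\begin{lemma}\label{lem: embedding}
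Let $U=I_3\times\Sph^1$. There are equivariant $f_1,\dots,f_L\in C_c^\infty(I_1\times\Sph^1)$ such that $v=(\mathcal Gf_1,\dots,\mathcal Gf_L):M\to\CC^L$ has the following properties at every $p\in\overline U$:
$$
v(p)\ne0,\qquad dv_p\text{ is injective},\qquad v(p')\ne v(p)\ \text{ for all }p'\in M\setminus\{p\}.
$$
\end{lemma}

\begin{proof}
Let $\Lambda(\phi)$ be one of the functionals $\phi(p)$, $\phi(p)-\phi(p')$ with $p'\ne p$, or $d\phi_p(\xi)$ with $0\ne\xi\in T_pM$.

\smallskip
\noindent\textbf{Claim.} $\Lambda(\mathcal Gf)\ne0$ for some equivariant $f\in C_c^\infty(I_1\times\Sph^1)$.
\smallskip

Identify $e^{it}\varphi$ with the function $\varphi$ on $H$. Then $\Delta_b$ becomes a second order operator $\mathcal L$ on $H$, whose principal symbol is a nonzero polynomial at each point. The functional $\Lambda$ becomes a nonzero distribution of order at most $1$, supported at one or two points.

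By the hypoelliptic estimates, $\mu(f)=\Lambda(\mathcal Gf)$ defines a distribution on $H$. Since $\mathcal G(-\mathcal Lf)=f$ for test functions $f$, we have $-\mathcal L^{\top}\mu=\Lambda$, where $\mathcal L^\top$ is the transpose. Also $\Delta_b(e^{-it}\mu)=e^{-it}\mathcal L^\top\mu$. So $e^{-it}\mu$ is smooth and harmonic on the connected set $(H\setminus\supp\Lambda)\times\Sph^1$.

If the claim is false, then $\mu=0$ on $I_1$, and Bony's theorem shows that $\mu$ is supported in the finite set $\supp\Lambda$. Since $\Lambda\ne0$, $\mu$ is a nonzero combination of derivatives of point masses. Applying $\mathcal L^\top$ multiplies its top order part at each point by the principal symbol. Thus $\mathcal L^\top\mu$ has order at least $2$, a contradiction. This proves the claim.

By the claim and compactness, finitely many functions $\mathcal Gf$ give a map which is nonzero and immersive on $\overline U$. This map separates distinct points $p\in\overline U$ and $p'\in M$ if they are sufficiently close. By \eqref{eq: decay}, it also separates them if $p'$ lies outside a large compact set. The remaining pairs lie in a compact set disjoint from the diagonal, so finitely many further components separate them.
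\end{proof}

\begin{proposition}[Construction of the bubble]\label{prop: bubble}
There is a smooth Riemannian metric $g_0$ on $\CC^L$, Euclidean outside a compact subset of $\CC^L\setminus\{0\}$, for which $v$ is harmonic.
\end{proposition}

\begin{proof}
Let $g_E=\langle\cdot,\cdot\rangle$ be the real Euclidean metric, and put $\gamma_0=v^*g_E$. Since $v$ is equivariant, $\gamma_0$ is invariant. Its components are Schwartz functions by \eqref{eq: decay}. By \eqref{eq: conservation}, $\Div\gamma_0=\langle\Delta_bv,dv\rangle$ has compact support in $I_1$. With $\gamma_1,\gamma_2$ from Proposition \ref{prop: divergence}, set
$$
\gamma=\gamma_0-\gamma_1+A\gamma_2 .
$$
Then $\Div\gamma=0$, and $\gamma-\gamma_0$ has compact support in $I_2$. For large $A$, the tensor $\gamma$ is positive definite on $\overline U$: over $\overline{I_1}$ because $\gamma_2$ is, and elsewhere because $\gamma\ge\gamma_0$.

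By Lemma \ref{lem: embedding} and \eqref{eq: decay}, for small $\rho'>0$ the map
$$
(p,\eta)\mapsto v(p)+\eta,\qquad p\in I_{5/2}\times\Sph^1,\quad\eta\perp dv_p(T_pM),\quad|\eta|<\rho',
$$
is a diffeomorphism onto an open set $\mathcal O$ which does not contain $0$ and meets $v(M)$ only in $\{\eta=0\}$. Let $\mathsf p(p,\eta)=p$. Let $\beta=\beta(|\eta|)\in[0,1]$ be a cut-off function equal to $1$ near $0$, and define
$$
g'=g_E+\beta\,\mathsf p^*(\gamma-\gamma_0).
$$
Along $\{\eta=0\}$, this is the orthogonal sum of $\gamma$ and the Euclidean metric on the normal bundle. So $g'$ is a Riemannian metric if $\beta$ has small support, and it is Euclidean outside a compact subset of $\mathcal O$.

We have $v^*g'=\gamma$. Hence, by \eqref{eq: conservation}, $\tau'=\tau_{g'}(v)$ is a normal field. It has compact support in $I_2\times\Sph^1$. Define
$$
\omega(p,\eta)=\beta(|\eta|)\frac{\langle\eta,\tau'(p)\rangle}{\tr\gamma(p)},\qquad g_0=e^{2\omega}g',
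$$
where $\omega$ is extended by zero. Along $v$ we have $\omega=0$ and $(\tr\gamma)\nabla^{g'}\omega=\tau'$. The formula for a conformal change of connection gives
$$
\tau_{g_0}(v)=\tau'+2\sum_id\omega(X_iv)X_iv-(\tr\gamma)\nabla^{g'}\omega=0 .
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bubble}]
Identifying opposite faces of a large cube in $\CC^L$, we obtain a torus $(N_0,g_0)$ containing the image of $v$. We regard $v$ as a map on $\Gamma$. Then $v\circ P$ is smooth, nonconstant and harmonic on $G$.

Let $\varpi:G\to H$ be the composition of $P$ with the projection. By \eqref{eq: decay} and scaling,
$$
E(v\circ P,B_R(0))\le CR^Q\int_{B_1(0)}e^{-2\kappa R|\varpi(x)|}dx\le CR^Q\int_He^{-2\kappa R|x|}dx\le CR^{Q-q}.
$$
Since $q\ge3$, the theorem follows.
\end{proof}

\section{Bubbles with values in round spheres}

Here we use a suspension ansatz in the spirit of Smith \cite{Smith}. The horizontal frame of $\He^n$ consists of the fields $\partial_{x_j}-\frac12y_j\partial_t$ and $\partial_{y_j}+\frac12x_j\partial_t$. With $r=|z|$ and $\partial_\theta=\sum_j(x_j\partial_{y_j}-y_j\partial_{x_j})$, we have
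$$
\Delta_b=\Delta_z+\partial_\theta\partial_t+\tfrac14r^2\partial_t^2 .
$$

\begin{proof}[Proof of Theorem \ref{thm: spheres}]
Let $n\ge1$, let $m$ be a large integer, and consider the unit vector $\Psi=e^{-2imt}(z/r)^{\otimes m}$ in $(\CC^n)^{\otimes m}$. Its components are spherical harmonics of degree $m$ in $z/r$. Therefore $\nabla_br\cdot\nabla_b\Psi=0$ and
$$
\Delta_b\Psi=-W_m\Psi,\qquad W_m=m^2\Big(r-\frac1r\Big)^2+\frac{2m(n-1)}{r^2}.
$$
The map $v=(\sin f(r)\,\Psi,\cos f(r))$ takes values in $\Sph^{2n^m}$ and has energy density $f'^2+W_m\sin^2f$. It is harmonic on $\{r>0\}$ provided that
\begin{equation}\label{eq: ode}
f''+\frac{2n-1}{r}f'=W_m\sin f\cos f .
\end{equation}

We minimize
$$
\mathcal J_m(f)=\int_0^\infty(f'^2+W_m\sin^2f)\,r^{2n-1}dr
$$
among $f\in H^1_{\rm loc}(0,\infty)$ with $f(1/2)\le\pi/2\le f(2)$. Truncation to $[0,\pi]$ does not increase $\mathcal J_m$, so the direct method gives a minimizer $f$ with values in $[0,\pi]$. A competitor which rises linearly from $0$ to $\pi$ on $|r-1|\le m^{-1/2}$ gives $\mathcal J_m(f)\le C\sqrt m$.

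On each of the intervals $I=[1/4,1/2]$ and $I=[2,3]$ we have $W_m\ge m^2$. Hence
$$
\sup_I\sin^2f\le C\int_I\sin^2f+2\int_I|\sin f||f'|\le Cm^{-1/2}.
$$
For large $m$, this gives $f(1/2)<\pi/4$ and $f(2)>3\pi/4$. On $(0,1/2)$ we may replace $f$ by $\min\{f,\pi-f,f(1/2)\}$, and on $(2,\infty)$ by $\max\{f,\pi-f,f(2)\}$, without increasing $\mathcal J_m$. The constraints are inactive, so $f$ solves \eqref{eq: ode}. Since $f>3\pi/4$ on $(2,\infty)$ and $\mathcal J_m(f)<\infty$, we have $f(r)\to\pi$ as $r\to\infty$.

On $(0,1/2]$ we have $0\le f\le\pi/4$, so the right side of \eqref{eq: ode} is at least $m^2f/(4r^2)$. For large $m$, comparison with the supersolutions $8r^3+\e r^{-1}$, $\e\downarrow0$, gives $f\le8r^3$. Interior estimates for \eqref{eq: ode} then give $f'=O(r^2)$ and $f''=O(r)$. Thus $v$ extends across $\{z=0\}$ as a $C^2$ harmonic map. Since $\partial_tv$ is a fixed linear function of $v$, the equation is an elliptic system in $z$, and $v$ is smooth.

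The energy density of $v$ does not depend on $t$, and its integral over $\CC^n$ is $\Theta_m=|\Sph^{2n-1}|\min\mathcal J_m$. Hence $E(v,B_R(0))\le C\Theta_mR^2$, which proves (1).

If $n=1$, the target is $\Sph^2$. The maps $u_k=v\circ\delta_k$ converge locally weakly to a constant, and their energy measures converge to $\Theta_m\,dt|_{\{z=0\}}$. In this case $W_m=m^2W_1$. Using each minimizer as a competitor for the neighboring problem, we obtain
$$
0<\Theta_{m+1}-\Theta_m\le\big((1+1/m)^2-1\big)\Theta_m\le Cm^{-1/2}.
$$
For large $m$, the numbers $\Theta_m$ and $\Theta_{m+1}$ cannot both belong to $8\pi\mathbb Z$. A harmonic map $\Sph^2\to\Sph^2$ has energy $8\pi|\deg|$, so (2) follows.
\end{proof}

\section{Proof of the main theorem}

Let $\Omega'=P(\Omega)\subset\Gamma$, and let $K\subset H$ be any nonempty compact nowhere dense set. We shall construct a map with
\begin{equation}\label{eq: singular set}
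\sing(u)=\Omega\cap\varpi^{-1}(K).
\end{equation}
Let $v$ and $g_0$ be as in Proposition \ref{prop: bubble}. Fix $\rho>0$ such that $g_0$ is Euclidean on $\{y\in\CC^L:|y|\le2\rho\}$.

\subsection{Cutting off the bubbles}

Since $K$ is nowhere dense, there is a bounded sequence of distinct points $a_j\in H\setminus K$ whose set of accumulation points is $K$. Choose pairwise disjoint closed balls $D_j\subset H\setminus K$, centered at $a_j$, with radii tending to $0$. Let $\chi_j\in C_c^\infty(\operatorname{int}D_j)$ take values in $[0,1]$ and equal $1$ near $a_j$. With $\tilde a_j=(a_j,0)\in\Gamma$ and $\e_j>0$, define
$$
v_j(p)=\chi_j(p)\,v\big(\delta_{1/\e_j}(\tilde a_j^{-1}p)\big),\qquad R_j=\tau_{g_0}(v_j),\qquad F_j=\langle R_j,dv_j\rangle .
$$

Fix $j$ and let $\e_j\to0$. Since $v$ is harmonic, $R_j$ is supported over a fixed compact set $A_j\subset D_j\setminus\{a_j\}$. By \eqref{eq: decay}, the left invariant derivatives of $v_j$ of order $l$ are $O(\e_j^{-3l}e^{-c_j/\e_j})$ over $A_j$, for some $c_j>0$. In particular, for small $\e_j$ we have $|v_j|<\rho$ and $R_j=\Delta_bv_j$ there. Translation in $t$ multiplies $v_j$ and $R_j$ by the same phase, so $F_j$ is invariant. Also, by scaling,
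$$
E(v_j,\Omega')\le C\e_j^{q-2}+o(1)\to0 .
$$

Let $\vartheta>0$ be a small number, to be fixed below. We choose each $\e_j$ so small that $|v_j|<\rho$ over $A_j$ and
\begin{equation}\label{eq: choice}
\begin{gathered}
\|R_j\|_{C^{j+2}}+\|\langle v_j,R_j\rangle\|_{C^{j+2}}+\|F_j\|_{C^{j+2}}\le\vartheta2^{-j},\\
E(v_j,\Omega')\le2^{-j}.
\end{gathered}
\end{equation}
The norms are taken on $\Gamma$ with respect to the left invariant frame.

If $G=\He^n$ with $n\ge2$, then $G=\Gamma$ is of type I and $q=2n\ge4$. In this case $\int_{\Omega}(1+|\nabla_bv_j|)|Tv_j|\le C\e_j^{q-3}+o(1)$, and we require in addition that
\begin{equation}\label{eq: vertical}
\int_\Omega(1+|\nabla_bv_j|)|Tv_j|\le2^{-j}.
\end{equation}

\subsection{Construction of the target}

The group $\Gamma$ has global coordinates which are annihilated by $\Delta_b$. They are $(x_1,\dots,x_d,t)$ in type I and $(x,y,z,t-y^3/6)$ in type II. Let $\gamma_*$ be the Euclidean metric in these coordinates. By \eqref{eq: conservation}, $\Div\gamma_*=0$.

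Let $\zeta\in C_c^\infty(\Gamma)$ equal $1$ near $\overline{\Omega'}$. Let $\beta_0\in C_c^\infty(\{|y|<2\rho\})$ equal $1$ for $|y|\le\rho$. For $k\in\N\cup\{\infty\}$, put
$$
w_k=\sum_{j\le k}v_j,\qquad\sigma_k=-\mathcal S\sum_{j\le k}F_j,\qquad\Phi_k(p,y)=2\beta_0(y)\sum_{j\le k}\langle y-v_j(p),R_j(p)\rangle .
$$
On $\Gamma\times\CC^L$, with points $(p,y)$, define
$$
g_k=\gamma_*+g_0+\zeta\,\big(\sigma_k+\Phi_k\,dx_1^2\big).
$$
By \eqref{eq: choice} and Proposition \ref{prop: divergence}(a), these tensors are smooth, also for $k=\infty$, and $g_k\to g_\infty$ in $C^\infty$. The last term is $O(\vartheta)$ uniformly in $k$. We fix $\vartheta$ so small that every $g_k$ is positive definite.

Outside a fixed compact set, $g_k=\gamma_*+g_0$. Identifying opposite faces of a large cube in each factor, we obtain metrics $g_k$ on a torus $N$. Define
$$
u_k:\Omega'\to N,\qquad u_k(p)=(p,w_k(p)).
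$$

\begin{lemma}\label{lem: harmonic}
For finite $k$, the map $u_k$ is smooth and harmonic with respect to $g_k$.
\end{lemma}

\begin{proof}
The maps $v_j$ have disjoint supports, so $\tau_{g_0}(w_k)=\sum_{j\le k}R_j$. On $\supp R_j$ we have $w_k=v_j$ and $|w_k|<\rho$. Hence
\begin{equation}\label{eq: potential}
\Phi_k(p,w_k(p))=0,\qquad\nabla_y\Phi_k(p,w_k(p))=2\sum_{j\le k}R_j(p).
\end{equation}

First we vary the second component. Since $|\nabla_bx_1|=1$, the energy density of a map $p\mapsto(p,w(p))$ is
$$
\tr(\gamma_*+\sigma_k)+\Phi_k(p,w)+|\nabla_bw|_{g_0}^2 .
$$
By \eqref{eq: potential}, the first variation at $w_k$ in a direction $\varphi\in C_c^\infty(\Omega',\CC^L)$ is
$$
2\int\Big\langle\sum_{j\le k}R_j,\varphi\Big\rangle-2\int\langle\tau_{g_0}(w_k),\varphi\rangle_{g_0}=0 .
$$
So $\tau_{g_k}(u_k)$ is orthogonal to $\{0\}\times\CC^L$.

Next, \eqref{eq: potential} gives $u_k^*g_k=\gamma_*+\sigma_k+w_k^*g_0$. By \eqref{eq: conservation} applied to $w_k$,
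$$
\Div(u_k^*g_k)=0-\sum_{j\le k}F_j+\sum_{j\le k}F_j=0 .
$$
By \eqref{eq: conservation} applied to $u_k$, the field $\tau_{g_k}(u_k)$ is also orthogonal to the tangent space of the graph of $w_k$. These two subspaces span the tangent space of $N$, so $\tau_{g_k}(u_k)=0$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $g=g_\infty$ and $u=u_\infty\circ P$. The $v_j$ are uniformly bounded, have disjoint supports, and have summable energies. Thus $u_k\to u_\infty$ pointwise and strongly in $W^{1,2}_b(\Omega')$. It follows that the smooth harmonic maps $u_k\circ P$ converge to $u$ pointwise and strongly in $W^{1,2}_b(\Omega)$. This proves (1).

All these maps take values in a compact subset of one coordinate chart of $N$. In that chart, the harmonic map equation reads
$$
\Delta_bu^a+\sum_{i,l,m}\Gamma^a_{lm}(u)X_iu^lX_iu^m=0,
$$
where $\Gamma^a_{lm}$ are the Christoffel symbols. Those of $g_k$ converge uniformly to those of $g$, so the equation passes to the limit and $u$ is weakly harmonic.

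The maps $u_k\circ P$ satisfy \eqref{eq: stationary} for all $V$. If $V$ is a contact field, the integrand is quadratic in the horizontal derivatives and converges in $L^1$. So $u$ is stationary. If $G=\He^n$, then \eqref{eq: vertical} gives the integrability stated in (2) and the $L^1$ convergence of $\langle X_iu_k,Tu_k\rangle_{g_k}$. Hence \eqref{eq: stationary} holds for every $V$, which proves (2).

We now verify \eqref{eq: singular set}. Away from $K\times\R$, the sum defining $w_\infty$ is locally finite, so $u$ is smooth outside $\varpi^{-1}(K)$. Let $\mathcal V\subset\Omega$ be an open neighborhood of a point of $\varpi^{-1}(K)$. The open set $\varpi(\mathcal V)$ contains some $D_j$. Over $a_j$ we have $|w_\infty|=|v(0)|>0$, and over $\partial D_j$ we have $w_\infty=0$. Since $w_\infty$ is continuous near these points, the essential oscillation of $w_\infty\circ P$ on $\mathcal V$ is at least $|v(0)|$. This bound does not depend on $\mathcal V$, which proves \eqref{eq: singular set}.

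Finally, take a closed cube in $H$ containing $\varpi(\Omega)$, and let $K$ be the complement in this cube of a dense open set of small measure. The push-forward of $dx|_\Omega$ by $\varpi$ has bounded density. So we can arrange that $|\Omega\setminus\varpi^{-1}(K)|<\e$, and the proof is complete.
\end{proof}

\end{document}
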